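\documentclass[11pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[final]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Hor}{\mathsf{H}}
\newcommand{\Ver}{\mathsf{V}}

\begin{document}

\title[Optimal correlation decay for planar Gaussian percolation]{The optimal correlation decay for the phase transition of planar Gaussian fields}
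\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which bounds on the decay of correlations force the excursion sets of a symmetric, positively correlated planar Gaussian field to have their phase transition at the zero level. Muirhead and Vanneuville proved that polynomial decay with exponent larger than two is enough. We prove that a bound $\kappa(x)\le\omega(|x|)$ on the covariance, with $\omega$ decreasing to zero, is enough \textit{if and only if} $\omega(r)\log\log r\to0$. More precisely, if $A=\limsup\omega(r)\log\log r$, then the largest possible critical level is of order $\sqrt A$. In particular, there is a smooth, mixing, positively correlated Gaussian field with the symmetries of the square that percolates at no level at all. This answers a question of Muirhead, Rivera and Vanneuville in the negative.

The main new tool is a family of Gaussian perturbations of arbitrarily small variance which, as far as crossings are concerned, switch off any prescribed set of Fourier modes of a field at one scale and switch it back on at the next.
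\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A centred Gaussian field has the same law as its negative, and in the plane a positive crossing in one direction blocks every negative crossing in the other. These two facts suggest that level set percolation should be critical at the zero level as soon as correlations tend to zero. We show that this is false, and we find the rate of decay at which it becomes true.

\medskip
Throughout, $f$ is a continuous, centred, stationary Gaussian field on $\R^2$ that is not identically zero, and we write
\[ \kappa(x)=\E[f(0)f(x)] \quad\text{and}\quad \calE_\ell=\{x: f(x)\ge-\ell\}. \]
We say that $f$ has a \textit{phase transition at the zero level} if both of the following hold:
\begin{itemize}
\item[(P1)] For each $\ell\le0$, almost surely no component of $\calE_\ell$ is unbounded;
\item[(P2)] For each $\ell>0$, almost surely exactly one component of $\calE_\ell$ is unbounded.
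\end{itemize}
The \textit{critical level} $\ell_c$ is the supremum of the levels $\ell$ at which all components of $\calE_\ell$ are almost surely bounded.

\subsection{Correlation decay and percolation}

Molchanov and Stepanov \cite{MS83} showed that $\ell_c<\infty$ for smooth fields with, roughly speaking, integrable covariance. Outside the Gaussian setting, they also constructed a smooth ergodic planar field that percolates at no level \cite{MS86}. Alexander \cite{Ale96} proved that the level lines of smooth, ergodic, positively correlated Gaussian fields are bounded, which is the content of (P1).

\medskip
Property (P2) was first obtained for the Bargmann--Fock field by Rivera and Vanneuville \cite{RV20}. Muirhead and Vanneuville \cite[Theorem 1.6]{MV20} then proved (P1) and (P2) for all fields $f=q\star W$, with $W$ the white noise, whose kernel $q$ is non-negative, sufficiently regular, symmetric, and $O(|x|^{-\beta})$ for some $\beta>2$. Their theorem is our starting point. Later work relaxed the positivity of $q$ \cite{Riv21}, and established sharpness in all dimensions \cite{Sev22} and for a class of strongly correlated fields \cite{Mui24}.

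\medskip
Closest to the present paper is the work of Muirhead, Rivera and Vanneuville \cite{MRV23}, which requires no positivity. Their standing hypothesis is that $\kappa(x)\to0$ and that
\begin{equation}\label{e.mrv}
f \text{ is a.s.\ } C^3, \text{ and } (f(0),f(x),\nabla f(0),\nabla f(x)) \text{ is non-degenerate for } x\ne0 .
\end{equation}
They prove $\ell_c\ge0$ for fields with the symmetries of the square, and they prove (P2) for isotropic fields such that $|\kappa(x)|(\log\log|x|)^{2+\delta}\to0$ for some $\delta>0$ \cite[Theorem 1.3]{MRV23}. They expected that isotropy and the rate of decay could both be dropped \cite[Remark 1.5]{MRV23}, and posed this as a question \cite[Section 1.5.2]{MRV23}.

\subsection{Statement of the main results}

We work with the following assumptions.

\begin{assumption}[$D_4$ symmetry]\label{a.sym}
The covariance $\kappa$ is $D_4$-symmetric, that is, invariant under the eight symmetries of the square $[-1,1]^2$.
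\end{assumption}

\begin{assumption}[Weak positivity]\label{a.weak}
$\kappa\ge0$.
\end{assumption}

\begin{assumption}[Regularity and strong positivity]\label{a.strong}
We have $f=q\star W$, where $q\ge0$ is $C^\infty$ and $D_4$-symmetric, $q$ and all its derivatives are in $L^2$, and the support of the Fourier transform $\hat q$ has non-empty interior.
\end{assumption}

Since $\kappa=q\star q$, Assumption \ref{a.strong} implies the other two. It also implies that $f$ is almost surely $C^\infty$, and that \eqref{e.mrv} holds (see \cite[Remark 1.2]{MRV23}). It contains every hypothesis of \cite[Theorem 1.6]{MV20} except the bounds on the decay of $q$ and its derivatives.

\medskip
An \textit{envelope} is a non-increasing function $\omega:[0,\infty)\to(0,\infty)$ that tends to zero. We set
\[ A(\omega)=\limsup_{r\to\infty}\,\omega(r)\log\log r \quad\text{and}\quad A(\kappa)=\limsup_{|x|\to\infty}\,|\kappa(x)|\log\log|x| . \]

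\begin{theorem}[The optimal decay condition]\label{t.main}
For every envelope $\omega$ the following are equivalent:
\begin{itemize}
\item[(i)] $\omega(r)\log\log r\to0$ as $r\to\infty$;
\item[(ii)] Every field that satisfies Assumptions \ref{a.sym} and \ref{a.weak}, and $\kappa(x)\le\omega(|x|)$ for all $x$, has a phase transition at the zero level;
\item[(iii)] Every field that satisfies Assumption \ref{a.strong}, and $\kappa(x)\le\omega(|x|)$ for all $x$, has a phase transition at the zero level.
\end{itemize}
\end{theorem}

This follows from two bounds on the critical level that match up to an absolute constant.

\begin{theorem}[Upper bound on the critical level]\label{t.upper}
Suppose that Assumptions \ref{a.sym} and \ref{a.weak} hold and that $A(\kappa)<\infty$. Then:
\begin{itemize}
\item Property \textup{(P1)} holds;
\item For each $\ell>\sqrt{2A(\kappa)}$, almost surely each of $\calE_\ell$ and $\{|f|\le\ell\}$ has exactly one unbounded component.
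\end{itemize}
The second statement remains true if Assumption \ref{a.weak} is replaced by \eqref{e.mrv}.
\end{theorem}

\begin{theorem}[Fields with a positive critical level]\label{t.lower}
There is an absolute constant $c_*>0$ with the following property. For every envelope $\omega$ with $A(\omega)\in(0,\infty]$ there is a field that satisfies Assumption \ref{a.strong}, has $\kappa(x)\le\omega(|x|)$ for all $x$, and has
\[ \ell_c\ge c_*\sqrt{A(\omega)} . \]
\end{theorem}

\begin{remark}
Theorem \ref{t.lower} is the main contribution of the paper, and it answers the question of \cite{MRV23} negatively. Theorem \ref{t.upper} is a refinement of the method of \cite{MRV23}. Its case $A(\kappa)=0$ contains \cite[Theorems 1.6 and 1.7]{MV20} and the supercritical part of \cite[Theorem 1.3]{MRV23}.
\end{remark}

\begin{remark}
The failure of (P2) cannot be seen at a fixed scale. By Propositions \ref{p.rsw} and \ref{p.boost}, the fields of Theorem \ref{t.lower} satisfy Russo--Seymour--Welsh (RSW) estimates at the zero level, and for each $\ell>0$ the set $\calE_\ell$ crosses a $2R\times R$ rectangle lengthwise with probability tending to one. Percolation is blocked at rare, random scales.
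\end{remark}

\subsection{A family of examples}

Let $\omega(r)=(\log\log(r+16))^{-\gamma}$ with $\gamma>0$, and consider the fields that satisfy Assumption \ref{a.strong} and $\kappa(x)\le\omega(|x|)$. If $\gamma>1$, all of them have a phase transition at the zero level. If $\gamma=1$, all of them have $0\le\ell_c\le\sqrt2$, and some have $\ell_c\ge c_*$. If $\gamma<1$, some have $\ell_c=\infty$. For these last fields, almost surely all components of $\{f\ge\ell\}$ and of $\{f\le\ell\}$ are bounded, for every $\ell\in\R$.

\subsection{The limits of the results}

We do not determine the best constant in front of $\sqrt A$, and our value of $c_*$ is very small. The examples make essential use of the two coordinate directions, so we make no claim that the condition in Theorem \ref{t.main} is necessary within the class of isotropic fields.

\subsection{Plan of the paper}

Section \ref{s.overview} fixes notation and explains the ideas, and Section \ref{s.gauss} contains the Gaussian estimates. Section \ref{s.rsw} proves the crossing estimates behind Theorem \ref{t.upper}. Section \ref{s.periodic} constructs the periodic fields behind Theorem \ref{t.lower}, and does not depend on Section \ref{s.rsw}. The theorems are proved in Section \ref{s.final}.

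\section{Overview of the methods and outline of the proof}\label{s.overview}

\subsection{Crossing thresholds and circuits}\label{s.notation}

Rectangles are closed and parallel to the axes, and $B_R$ is the closed disc of radius $R$ about the origin. For a continuous function $F$ and a rectangle $\calR$, let
\[ T_\calR(F)=\sup_\gamma\min_\gamma F , \]
where $\gamma$ ranges over the paths in $\calR$ from its left side to its right side. We abbreviate $T(a,b)=T_{[0,a]\times[0,b]}(f)$. For $r>0$ let
\[ \Hor_r(F)=\inf\{T_\calR(F): \calR \text{ has height } r\}, \]
where the position and the length of $\calR$ are arbitrary. Define $\Ver_r(F)$ in the same way, using vertical crossings of rectangles of width $r$. Both quantities are non-decreasing in $r$.

\medskip
If $S$ is a disc or a square centred at the origin, a \textit{circuit around $S$} is a closed path that avoids $S$ and has non-zero winding number about the origin. A connected set that meets $S$ and avoids such a circuit is bounded. We use two standard gluing facts:
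\begin{itemize}
\item[(G1)] The annulus $[-2r,2r]^2\setminus(-r,r)^2$ is the union of four rectangles with sides $4r$ and $r$. The union of lengthwise crossings of these rectangles contains a circuit around $(-r,r)^2$.
\item[(G2)] In a square grid, call the union of two cells with a common side a \textit{domino}. If a horizontal and a vertical domino share a cell, then their lengthwise crossings intersect.
\end{itemize}
The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\subsection{The origin of the iterated logarithm}

The rest of this section is informal. Let $\bar\kappa(r)=\sup_{|x|\ge r}|\kappa(x)|$. A crossing threshold at scale $R$ fluctuates at most like a Gaussian variable of variance about $\bar\kappa(\sqrt R)$. There are about $\log R$ dyadic scales between $\sqrt R$ and $R$, so the largest deviation among them is at most about $(2\bar\kappa\log\log R)^{1/2}$. This explains Theorem~\ref{t.upper}.

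\medskip
The union bound over scales looks very wasteful. The variance $\bar\kappa$ comes from the part of the field that stays correlated up to distance $R$, and all smaller scales see the \textit{same} realisation of that part. To show that the bound is nevertheless of the right order, we must make a single realisation produce $(\log R)^c$ substantially different thresholds.

\subsection{Switching modes off and on}

Consider a function $\alpha(x)+\beta(y)$, with $\alpha$ and $\beta$ periodic. Along the best horizontal line it is at least $\min\alpha+\max\beta$, and along the best vertical line it is at least $\max\alpha+\min\beta$. (Crossings along extremal lines are the basis of Muirhead's analysis of additive Gaussian fields \cite{Mui22}.) Let $\alpha$ and $\beta$ be sums of $d$ independent Gaussian modes at well separated frequencies. Some modes make a positive contribution to both quantities, and others make a negative one, so the totals are of order $\sqrt d$. If we could keep only the favourable modes, the totals would be of order $d$, which is $\sqrt d$ standard deviations.

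\medskip
A lacunary series of $K$ terms with coefficients of size $1/K$ has variance of order $1/K$, although its range almost fills a ball of radius one. We use such series to modulate the amplitudes of a prescribed set of modes. A horizontal path can then choose a height at which these modes of $\alpha$ are cancelled. It also loses the benefit of the same modes of $\beta$, so the modes are switched off. The key point is that a second modulation, at a larger scale, undoes this effect. We can therefore try all $2^d$ sets of modes in turn, and one of them is the unfavourable set. Each trial \textit{adds} $e^{O(d)}$ to the logarithm of the scale, so all trials are completed below a scale $R$ with $\log\log R=O(d)$.

\subsection{Outline of the proof}

The proof of Theorem \ref{t.lower} has three steps:
\begin{enumerate}
\item (Switching) Build a periodic Gaussian field that is very likely to exceed $c\sqrt d$ standard deviations along some circuit around the origin;
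\item (Positivity) Make its kernel non-negative by completing a square;
\item (Summation) Cut the kernel off, and add up infinitely many such kernels at rapidly increasing scales. The sharpness theorem of \cite{MV20} shows that the earlier terms do not destroy the circuits of the later ones.
\end{enumerate}

\section{Gaussian techniques}\label{s.gauss}

\subsection{Concentration of monotone functionals}

The first lemma is a variant of the superconcentration estimates of Chatterjee \cite{Cha14} and Tanguy \cite{Tan15}. Such estimates were applied to crossing thresholds in \cite{MRV23}.

\begin{lemma}\label{l.conc}
Let $S\subset\R^2$ be finite, let $X=f|_S$, and let $\Theta:\R^S\to[-\ell,0]$ be smooth, with $\partial_x\Theta\ge0$ for all $x$ and $\sum_x\partial_x\Theta\le1$. For $D\subset\R^2$ write $\nu_D=\sum_{x\in S\cap D}\partial_x\Theta$. Suppose that $r>0$ and $\delta\in(0,1)$ are such that $\E[\nu_D(X)]\le\delta$ for every square $D$ of side $3r$. Then for all $\lambda,t>0$ and $s\in(0,1)$,
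\[ \Pro\big[|\Theta(X)-\E\Theta(X)|>t\big]\le2e^{-\lambda t+\lambda^2V/2},\quad\text{where } V=\bar\kappa(r)+\kappa(0)\big(s+9e^{\lambda\ell}\delta^{s/2}\big). \]
\end{lemma}

\begin{proof}
For $\rho\in[0,1]$ let $X^\rho=\rho X+\sqrt{1-\rho^2}X'$, where $X'$ is an independent copy of $X$. We use two classical facts (see \cite{Cha14,Jan97}). The first is the covariance formula
\[ \mathrm{Cov}(\Phi(X),\Psi(X))=\int_0^1\sum_{x,y\in S}\kappa(x-y)\,\E[\partial_x\Phi(X)\partial_y\Psi(X^\rho)]\,d\rho \]
for smooth Lipschitz $\Phi$ and $\Psi$. The second is hypercontractivity, in the form $\E[\Phi(X)\Phi(X^\rho)]\le\|\Phi(X)\|_{1+\rho}^2$.

Partition the plane into squares $D$ of side $r$, and let $3D$ be the union of $D$ and its eight neighbours. Then
\[ \sum_{x,y}\kappa(x-y)\,\partial_x\Theta(X)\partial_y\Theta(X^\rho)\le\bar\kappa(r)+\kappa(0)J_\rho,\qquad J_\rho=\sum_D\nu_D(X)\nu_{3D}(X^\rho)\in[0,1]. \]
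Since $0\le\nu_D\le\nu_{3D}\le1$ and $\sum_D\nu_{3D}\le9$, hypercontractivity gives
\[ \E J_\rho\le\sum_D\big(\E\nu_{3D}(X)\big)^{2/(1+\rho)}\le9\delta^{(1-\rho)/2}. \]
Let $\psi(\theta)=\log\E e^{\theta(\Theta(X)-\E\Theta(X))}$ and $0<|\theta|\le\lambda$. We apply the covariance formula with $\Phi=e^{\theta\Theta}$ and $\Psi=\Theta$. For $\rho>1-s$ we use $J_\rho\le1$. For $\rho\le1-s$ we use the last display and the bound $e^{\theta\Theta(X)}\le e^{\lambda\ell}\,\E e^{\theta\Theta(X)}$. This yields
\[ \frac{\psi'(\theta)}{\theta}=\frac{\mathrm{Cov}(e^{\theta\Theta(X)},\Theta(X))}{\theta\,\E e^{\theta\Theta(X)}}\le V . \]
Hence $\psi(\pm\lambda)\le\lambda^2V/2$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Gaussian trigonometric polynomials}

Let $\T=\R/\Z$, and let $W_\T$ be the white noise on $\T^2$. We regard functions on $\T^2$ as periodic functions on $\R^2$. A trigonometric polynomial has \textit{degree} at most $n$ if its spectrum lies in $[-n,n]^2$. If $Q$ is a real trigonometric polynomial, then $Q\star W_\T$ is a stationary Gaussian trigonometric polynomial whose covariance has Fourier coefficients $|\hat Q(\xi)|^2$. In particular its variance is $\|Q\|_2^2$.

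\medskip
The next two lemmas are classical; the first is the Salem--Zygmund bound (see \cite{Kah85}).

\begin{lemma}\label{l.sup}
Let $X$ be a centred Gaussian trigonometric polynomial on $\T^2$, of degree at most $n\ge2$ and of variance at most $\sigma^2$ at each point. Then $\Pro[\|X\|_\infty>8\sigma\sqrt{\log n}]\le C/n$.
\end{lemma}

\begin{proof}
By Bernstein's inequality $\|\partial_iX\|_\infty\le2\pi n\|X\|_\infty$, the norm $\|X\|_\infty$ is at most twice the maximum of $|X|$ over a grid of $Cn^2$ points. At each of these points, $|X|$ exceeds $4\sigma\sqrt{\log n}$ with probability at most $2n^{-8}$.
\end{proof}

Call a set \textit{lacunary} if it has the form $\{\xi+\lambda_me\}_m$, with $\xi,e\in\R^2$, $e\ne0$ and $0<2\lambda_m\le\lambda_{m+1}$.

\begin{lemma}\label{l.four}
If the spectrum of a trigonometric polynomial $Q$ is covered by $n$ lacunary sets, then $\|Q^2\|_2\le\sqrt2\,n\|Q\|_2^2$.
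\end{lemma}

\begin{proof}
Split $Q$ into $n$ pieces $Q^{(i)}$ with disjoint lacunary spectra. A sum $\lambda_m+\lambda_{m'}$ determines the pair $\{m,m'\}$, so Parseval's identity gives $\|Q^{(i)}\|_4^4\le2\|Q^{(i)}\|_2^4$. Therefore $\|Q\|_4\le2^{1/4}\sum_i\|Q^{(i)}\|_2\le2^{1/4}\sqrt n\,\|Q\|_2$.
\end{proof}

\subsection{A process of small variance whose range fills a ball}

Let $U$ be a finite-dimensional Euclidean space, let $K\ge2$ be an integer, and let $\xi_m,\xi_m'$ be independent standard Gaussian vectors in $U$. Define
\begin{equation}\label{e.G}
G_U(t)=\frac{\sqrt{2/\pi}}{K}\sum_{m=1}^K\Big(\xi_m\cos\frac{2\pi t}{K^m}+\xi_m'\sin\frac{2\pi t}{K^m}\Big),\quad t\in\R .
\end{equation}
This process has period $K^K$. Its coordinates in an orthonormal basis are independent stationary processes with covariance
\[ \kappa_G(t)=\frac{2}{\pi K^2}\sum_{m=1}^K\cos\frac{2\pi t}{K^m}, \qquad\text{and}\quad \kappa_G(0)\le\frac1K . \]

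\begin{lemma}\label{l.ball}
Suppose that $K$ exceeds a suitable absolute constant and that $\dim U\le K^{1/10}$. Set $\delta=K^{-1/4}$. Then with probability at least $1-\delta$:
\begin{enumerate}
\item The set $G_U(\R)$ is within Hausdorff distance $\delta$ of the closed unit ball of $U$;
\item $|G_U(t)-G_U(t')|\le\delta$ whenever $|t-t'|\le3$;
\item $|G_U(0)|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k=\dim U\ge1$. Write $G_U(t)=\Gamma(t/K,\dots,t/K^K)$, where $\Gamma:\T^K\to U$ is obtained by replacing $t/K^m$ with $\theta_m$ in \eqref{e.G}. The support function of $\Gamma(\T^K)$ is the seminorm
\[ h(p)=\frac{\sqrt{2/\pi}}{K}\sum_m\big(\langle\xi_m,p\rangle^2+\langle\xi_m',p\rangle^2\big)^{1/2}. \]
For a unit vector $p$, this has mean $1$ and is a $K^{-1/2}$-Lipschitz function of the Gaussian vectors. Hence $\Pro[|h(p)-1|>\delta/4]\le2e^{-\sqrt K/32}$. Fix a $(\delta/4)$-net of the unit sphere with at most $(12/\delta)^k$ points, and let $\Sigma=K^{-1}\sum_m(|\xi_m|^2+|\xi_m'|^2)$. By the union bound and the inequalities of Chebyshev and Markov, outside an event of probability at most
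\[ 2(12/\delta)^ke^{-\sqrt K/32}+4/K+kK^{-1/2}\le\delta \]
we have $|h-1|\le\delta/4$ on the net, $\Sigma\le3k$, and (3). We assume these three bounds from now on.

The map $\Gamma$ is $2\pi\sqrt{3k}$-Lipschitz for the sup-distance on $\T^K$, which gives (2).

Since $h$ is a seminorm, the bound on the net implies $|h-1|\le3\delta/4$ on the whole sphere. So the convex hull of $\Gamma(\T^K)$ is within Hausdorff distance $3\delta/4$ of the unit ball. To remove the convex hull we use the probabilistic proof of the Shapley--Folkman theorem \cite{Cas75}. Each point of the hull is the mean of $\Gamma(\theta)$ for some random $\theta$. As $\Gamma$ is a sum of functions of one coordinate each, we may take the coordinates of $\theta$ to be independent. The variance of $\Gamma(\theta)$ is then at most $\Sigma/K$, so the point lies within $\sqrt{3k/K}$ of $\Gamma(\T^K)$.

Finally, given $\theta\in[0,1)^K$, the integer $t=\sum_m\lfloor K\theta_m\rfloor K^{m-1}$ is such that $t/K^m$ is within $1/K$ of $\theta_m$ modulo one, for every $m$. Thus $|G_U(t)-\Gamma(\theta)|\le2\pi\sqrt{3k}/K$. Since $\sqrt{3k/K}+2\pi\sqrt{3k}/K\le\delta/4$, we obtain (1).
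\end{proof}

\section{RSW estimates and crossing probabilities}\label{s.rsw}

This section proves the two propositions from which Theorem \ref{t.upper} follows.

\begin{proposition}[RSW estimates]\label{p.rsw}
There is an absolute constant $p>0$ such that, under Assumptions \ref{a.sym} and \ref{a.weak}, $\Pro[T(5R,R)\ge0]\ge p$ for all $R>0$. If in addition $\kappa(x)\to0$ as $|x|\to\infty$, then \textup{(P1)} holds.
\end{proposition}

\begin{proposition}[Crossings at positive levels]\label{p.boost}
Suppose that $\kappa(x)\to0$. Let $R\to\infty$ along a set of scales on which $\liminf\Pro[T(5R,R)>-\eps]>0$ for every $\eps>0$. Then $\Pro[T(4R,2R)\le-\ell]\to0$ for every $\ell>0$. If moreover $\gamma>0$ and $2\gamma A(\kappa)<\ell^2$, then for all sufficiently large scales in the set,
\begin{equation}\label{e.boost}
\Pro[T(4R,2R)\le-\ell]\le(\log R)^{-\gamma}.
\end{equation}
\end{proposition}

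The first is a routine consequence of a theorem of K\"ohler-Schindler and Tassion.

\begin{theorem}[{\cite[Theorem 1]{KT23}}]\label{t.kt}
For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. Consider a positively associated bond percolation on $\Z^2$ that is invariant under all symmetries of the lattice, and let $\pi(m,n)$ be the probability of a left-right crossing of $[-m,m]\times[-n,n]$. Then $\pi(\rho n,n)\ge\psi_\rho(\pi(n,\rho n))$ for all $n\ge1$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p.rsw}]
Declare an edge of $\frac{R}{2n}\Z^2$ open if $f>0$ at its midpoint. This model is invariant, and it is positively associated by Pitt's theorem \cite{Pit82}. It is self-dual, because an edge and its dual have the same midpoint and $-f$ has the law of $f$. So squares are crossed with probability at least $1/2$, and by Theorem \ref{t.kt} a $5R\times R$ lattice rectangle is crossed lengthwise with probability at least $p=\psi_5(1/2)$. Letting $n\to\infty$ and using the continuity of $f$ gives the first statement.

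Let $T^\circ_R$ be the supremum of $\min_\gamma f$ over the circuits $\gamma$ in $S=[-2R,2R]^2$ around $(-R,R)^2$. The same argument, with (G1) and positive association on the lattice, gives $\Pro[T^\circ_R\ge0]\ge p^4$. Put $\zeta=\int_Sf$. By Assumption \ref{a.weak}, the continuous function $k(x)=\E[\zeta f(x)]/\E[\zeta^2]$ is strictly positive on $S$. The field $f-\zeta k$ is independent of $\zeta$, and when it is held fixed, $T_R^\circ$ is strictly increasing in $\zeta$. Hence $\Pro[T^\circ_R=0]=0$, and so $\Pro[T^\circ_R>0]\ge p^4$.

It follows that, with probability at least $p^4$, around every disc there is a circuit on which $f>0$. This event is translation invariant. Since $\kappa\to0$ the field is ergodic, so the event has probability one. Applying this to $-f$ proves (P1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.boost}]
We make the influences small by averaging over translations, an idea of Benjamini, Kalai and Schramm \cite{BKS03}. Let $\Lambda=\log\log R$ and $\mathcal V=\Z^2\cap[0,R]^2$. For $v\in\mathcal V$ let $\calR_v=v+[-R,4R]\times[0,R]$, and define
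\[ \tau_v=\max\{-\ell,\min\{T_{\calR_v}(f),0\}\},\qquad \Theta=\frac1\Lambda\log\Big(\frac1{|\mathcal V|}\sum_{v\in\mathcal V}e^{\Lambda\tau_v}\Big)\in[-\ell,0]. \]
Every left-right crossing of $\calR_v$ contains one of $[0,4R]\times[0,2R]$. Therefore
\begin{equation}\label{e.incl}
\{T(4R,2R)\le-\ell\}\subseteq\{\Theta=-\ell\}.
\end{equation}
We claim that, for large $R$ and all $\lambda,t>0$,
\begin{equation}\label{e.conc}
\Pro[|\Theta-\E\Theta|>t]\le2e^{-\lambda t+\lambda^2V/2},\qquad V=\bar\kappa(\sqrt R)+\kappa(0)\big(\Lambda^{-2}+9e^{\lambda\ell}R^{-1/(4\Lambda^2)}\big).
\end{equation}

To prove this, replace $f$ in the definition of $\tau_0$ by its piecewise bilinear interpolation from the grid $\frac1n\Z^2$. The result is a function of finitely many values of $f$, which is non-decreasing and $1$-Lipschitz for the sup-norm. Convolve this function with a smooth probability density supported in the ball of radius $1/n$, and call the outcome $\tau^n_0$. Let $\tau^n_v$ be its translate by $v$, and define $\Theta^n$ from the $\tau_v^n$ as above. Then $\Theta^n\in[-\ell,0]$, and $\Theta^n\to\Theta$ almost surely.

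The gradient of $\tau_v^n$ has non-negative entries with sum at most one. By stationarity, its expectation is the translate by $v$ of a measure $\mu$ of mass at most one. The gradient of $\Theta^n$ is a convex combination of these gradients, with weights at most $e^{\Lambda\ell}/|\mathcal V|$. So, in the notation of Lemma \ref{l.conc}, every square $D$ of side $3\sqrt R$ satisfies
\[ \E\nu_D\le\frac{e^{\Lambda\ell}}{R^2}\sum_{v}\mu(D-v)\le\frac{(\log R)^\ell(3\sqrt R+1)^2}{R^2}\le R^{-1/2} \]
for large $R$. Lemma \ref{l.conc} with $r=\sqrt R$, $\delta=R^{-1/2}$ and $s=\Lambda^{-2}$ gives \eqref{e.conc} for $\Theta^n$, and we let $n\to\infty$.

\medskip
For fixed $\lambda$ we have $V\to0$ as $R\to\infty$. As $\lambda$ is arbitrary, $\Theta-\E\Theta\to0$ in probability. Given $\eps>0$, there is a $p'>0$ such that $\Pro[\tau_v>-\eps]\ge p'$ at all large scales under consideration. So with probability at least $p'/2$, a proportion at least $p'/2$ of the $\tau_v$ exceed $-\eps$, and in that case $\Theta\ge-\eps-\Lambda^{-1}\log(2/p')$. It follows that $\E\Theta\to0$. Together with \eqref{e.incl}, this proves the first statement.

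For the second, choose $A'>A(\kappa)$ and $t\in(0,\ell)$ with $2\gamma A'<t^2$, and take $\lambda=t\Lambda/A'$. We have $\bar\kappa(\sqrt R)\le(A(\kappa)+o(1))/\Lambda$, and the other terms in $V$ are $o(1/\Lambda)$. Thus $V\le A'/\Lambda$ for large $R$, and the bound in \eqref{e.conc} is at most $2(\log R)^{-t^2/(2A')}$. Since $\E\Theta\to0$, \eqref{e.incl} gives \eqref{e.boost}.
\end{proof}

\section{A periodic field with a high circuit}\label{s.periodic}

The following proposition is the heart of the paper.

\begin{proposition}\label{p.periodic}
There is an absolute constant $c_1>0$ such that, for every large integer $M$, there is a $D_4$-symmetric trigonometric polynomial $Q_M\ge0$ on $\T^2$, of degree at most $M$ and with $\|Q_M\|_2=1$, that has the following property. With probability tending to one as $M\to\infty$, there is a circuit in $[-2,2]^2$ around $(-1/M,1/M)^2$ on which
\[ Q_M\star W_\T\ge c_1\sqrt{\log\log M}. \]
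\end{proposition}

In this section $(x,y)$ denotes a point of the plane. We set
\begin{gather*}
d=\big\lfloor\tfrac1{16}\log\log M\big\rfloor,\qquad N=2^d,\qquad a=N^3,\qquad \eps=N^{-2},\\
K=N^{20},\qquad P=K^K,\qquad r_j=P^{3j},\qquad L=r_{2N}.
\end{gather*}
All estimates are for $d$ large, and `with high probability' refers to the limit $d\to\infty$. Since $\log L=6NK\log K$, we have
\begin{equation}\label{e.deg}
\log(5^{d+1}L)\le N^{22}\le e^{16d}\le\log M .
\end{equation}

\subsection{The construction}

For $1\le i\le d$, let $E_i$ be the four-dimensional space of real functions spanned by $\cos(2\pi kt)$ and $\sin(2\pi kt)$ with $k\in\{5^i,2\cdot5^i\}$. Let $E=\bigoplus_iE_i$, with the inner product of $L^2(\T)$. Every $\alpha\in E$ has mean zero and satisfies $\|\alpha\|_\infty\le2\sqrt d\,\|\alpha\|_2$. For $\alpha,\beta\in E$ we write
\[ (\alpha\oplus\beta)(x,y)=\alpha(x)+\beta(y). \]
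List the subsets of $\{1,\dots,d\}$ as $I_1,\dots,I_N$. Let $U_n=\bigoplus_{i\notin I_n}E_i$, and let $\calB_n$ be the closed ball of radius $d$ in $U_n$ for the norm $\|\cdot\|_2$.

\medskip
We take the following random objects, all independent:
\begin{itemize}
\item Two standard Gaussian vectors $Z$ and $Z'$ in $E$;
\item For $1\le j\le2N$, two real processes $g_j$ and $h_j$, each distributed as $t\mapsto a\,G_\R(t/r_{j-1})$;
\item For $1\le j\le2N$ and $n=\lceil j/2\rceil$, two $U_n$-valued processes $u_j$ and $v_j$, each distributed as $t\mapsto d\,G_{U_n}(t/(Pr_{j-1}))$.
\end{itemize}
Write $u_j(t;t')$ for the value at $t'$ of the function $u_j(t)\in E$, and similarly for $v_j$. Define
\[ \Delta_j(x,y)=g_j(x)+h_j(y)+\begin{cases}u_j(x;y)+v_j(y;x),& j\text{ odd},\\ u_j(x;x)+v_j(y;y),& j\text{ even},\end{cases} \]
and
\[ Y_0=0,\qquad Y_j=\Delta_1+\dots+\Delta_j,\qquad F^\circ=Z\oplus Z'+Y_{2N}. \]
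The term $\Delta_{2n-1}$ will switch off the modes outside $I_n$, and $\Delta_{2n}$ will switch them back on. The role of $g_j$ and $h_j$ is to provide places where a crossing can move sideways at no cost.

\medskip
Let $\mathcal G$ be the event that the $8N$ underlying copies of \eqref{e.G} all satisfy the conclusions of Lemma \ref{l.ball}. Since $K^{-1/4}=N^{-5}$, we have $\Pro[\mathcal G]\ge1-8N^{-4}$. Note that $2d^{3/2}K^{-1/4}\le aK^{-1/4}=\eps$. So, measuring distances in $E$ in the \textit{sup-norm}, the following hold on $\mathcal G$:
\begin{itemize}
\item[(a)] The ranges of $g_j$ and $h_j$ are within Hausdorff distance $\eps$ of $[-a,a]$. These functions have period $Pr_{j-1}$, and they vary by at most $\eps$ on intervals of length $3r_{j-1}$.
\item[(b)] The ranges of $u_j$ and $v_j$ are within Hausdorff distance $\eps$ of $\calB_{\lceil j/2\rceil}$; in particular their values have norm at most $N$. These functions have period $P^2r_{j-1}$, and they vary by at most $\eps$ on intervals of length $3Pr_{j-1}$.
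\item[(c)] All four functions have norm at most $2\eps$ on $[-3r_{j-1},3r_{j-1}]$.
\end{itemize}

\subsection{Switching modes off and on}

We first describe how one step changes the thresholds. The lemma below is deterministic. It says that a horizontal crossing may choose the value of a slowly varying function of $y$, must accept every value of a slowly varying function of $x$, and may adapt its route at smaller scales to both.

\begin{lemma}\label{l.step}
Let $0<r\le r'\le r''$, and let $F:\R^2\to\R$ be continuous. Suppose that:
\begin{itemize}
\item The functions $g,h:\R\to[-a-\eps,\infty)$ are continuous and $r'$-periodic, have maximum at least $a-\eps$, and vary by at most $\eps$ on intervals of length $r$;
\item The maps $x\mapsto\mathsf u_x$ and $y\mapsto\mathsf v_y$, from $\R$ to the space of bounded continuous functions on $\R^2$ with the sup-norm, are continuous and $r''$-periodic, and vary by at most $\eps$ on intervals of length $2r'$.
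\end{itemize}
Let $F'(x,y)=F(x,y)+g(x)+h(y)+\mathsf u_x(x,y)+\mathsf v_y(x,y)$. Then
\[ \Hor_{3r''}(F')\ge\sup_{y_0}\,\inf_{x_0}\,\min\big\{\Hor_r(F+\mathsf u_{x_0}+\mathsf v_{y_0}),\ \Ver_r(F+\mathsf u_{x_0}+\mathsf v_{y_0})+2a\big\}-6\eps . \]
\end{lemma}

\begin{proof}
Fix $y_0$, a number $\theta$ strictly smaller than the corresponding infimum, and a horizontal strip $\R\times[b,b+3r'']$. By periodicity we may assume that $y_0\in[b,b+r'']$. Choose $y_1\in[y_0,y_0+r']$ at which $h$ is maximal, and let $J=[y_1,y_1+r]\subseteq[b,b+3r'']$. For $y\in J$ we have $h(y)\ge a-2\eps$ and $\|\mathsf v_y-\mathsf v_{y_0}\|_\infty\le\eps$.

Let $(t_k)_{k\in\Z}$ be points at which $g$ is maximal, with $t_{k+1}=t_k+r'$. Set
\[ \calR_k=[t_k,t_{k+1}+r]\times J,\qquad S_k=[t_k,t_k+r]\times J,\qquad F_k=F+\mathsf u_{t_k}+\mathsf v_{y_0}. \]
On $\calR_k$ we have $g(x)\ge-a-\eps$ and $\|\mathsf u_x-\mathsf u_{t_k}\|_\infty\le\eps$. On $S_k$ we also have $g(x)\ge a-2\eps$. Hence
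\[ F'\ge F_k-5\eps\ \text{ on }\calR_k,\qquad F'\ge F_k+2a-6\eps\ \text{ on }S_k . \]
By the choice of $\theta$, there are a left-right crossing $\gamma_k$ of $\calR_k$ and a bottom-top crossing $\gamma_k'$ of $S_k$ on which $F'\ge\theta-6\eps$. Both $\gamma_{k-1}$ and $\gamma_k$ contain left-right crossings of $S_k$, so both meet $\gamma'_k$. The union of all these paths is therefore path-connected, and it contains a left-right crossing of every rectangle of the form $[x',x'']\times[b,b+3r'']$.
\end{proof}

For $\alpha\in E$ and $0\le j\le2N$ we define
\begin{align*}
m_j^-(\alpha)&=\min\alpha, & m_j^+(\alpha)&=\max\alpha && \text{if $j$ is even},\\
m_j^-(\alpha)&=\max_{w\in\calB_n}\,\min(\alpha+w), & m_j^+(\alpha)&=\min_{w\in\calB_n}\,\max(\alpha+w) && \text{if } j=2n-1 .
\end{align*}
These functionals are $1$-Lipschitz for the sup-norm. They vanish at $0$, because elements of $E$ have mean zero. In particular $|m_j^\pm(\alpha)|\le\|\alpha\|_\infty$.

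\begin{claim}\label{c.ind}
On $\mathcal G$, for all $0\le j\le2N$ and all $\alpha,\beta\in E$ of sup-norm at most $(2N+1-j)N$,
\begin{align*}
\Hor_{r_j}(Y_j+\alpha\oplus\beta)&\ge m_j^-(\alpha)+m_j^+(\beta)-8j\eps,\\
\Ver_{r_j}(Y_j+\alpha\oplus\beta)&\ge m_j^+(\alpha)+m_j^-(\beta)-8j\eps .
\end{align*}
\end{claim}

\begin{proof}
We use induction on $j$. For $j=0$ we have $r_0=1$, and we take a horizontal line on which $\beta$ is maximal, or a vertical line on which $\alpha$ is maximal.

Suppose that both bounds hold for $j-1$. The definition of $Y_j$, and properties (a) and (b), are unchanged if we exchange $x$ with $y$, each $g_i$ with $h_i$, and each $u_i$ with $v_i$. So it is enough to prove the first bound for $j$. Apply Lemma \ref{l.step} with $F=Y_{j-1}+\alpha\oplus\beta$, $g=g_j$, $h=h_j$, $(r,r',r'')=(r_{j-1},Pr_{j-1},P^2r_{j-1})$ and
\[ (\mathsf u_x,\mathsf v_y)=\begin{cases}\big(0\oplus u_j(x),\ v_j(y)\oplus0\big),& j\text{ odd},\\ \big(u_j(x)\oplus0,\ 0\oplus v_j(y)\big),& j\text{ even}.\end{cases} \]
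Then $F'=Y_j+\alpha\oplus\beta$ and $3r''\le r_j$. Writing $u=u_j(x_0)$ and $v=v_j(y_0)$, we have
\[ F+\mathsf u_{x_0}+\mathsf v_{y_0}=Y_{j-1}+\alpha'\oplus\beta',\qquad(\alpha',\beta')=\begin{cases}(\alpha+v,\ \beta+u),& j\text{ odd},\\ (\alpha+u,\ \beta+v),& j\text{ even}.\end{cases} \]
By (b), the induction hypothesis applies to $(\alpha',\beta')$. The two lower bounds that it provides differ by at most $4(2N+1)N\le2a$. So the minimum in Lemma \ref{l.step} is at least the first of them. Replacing the ranges of $u_j$ and $v_j$ by $\calB_n$, where $n=\lceil j/2\rceil$, costs at most $2\eps$. We obtain
\[ \Hor_{r_j}(Y_j+\alpha\oplus\beta)\ge\max_{v\in\calB_n}\,\min_{u\in\calB_n}\big(m^-_{j-1}(\alpha')+m^+_{j-1}(\beta')\big)-8j\eps . \]
If $j$ is odd, the max-min equals $m_j^-(\alpha)+m_j^+(\beta)$ by definition.

If $j$ is even, it equals $\min_um^-_{j-1}(\alpha+u)+\max_vm^+_{j-1}(\beta+v)$. Taking $w=-u$ in the definition of $m^-_{j-1}$ shows that
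\[ m^-_{j-1}(\alpha+u)\ge\min\alpha\quad\text{for every }u\in\calB_n. \]
Next, let $t^*$ be a point at which $\beta$ is maximal, and choose $v\in\calB_n$ to maximise $v(t^*)$. Since $\calB_n=-\calB_n$, we have $v(t^*)+w(t^*)\ge0$ for all $w\in\calB_n$. Evaluating $\beta+v+w$ at $t^*$ gives
\[ m^+_{j-1}(\beta+v)\ge\max\beta. \]
This completes the induction.
\end{proof}

\subsection{Finding the circuit}

We now select the step at which exactly the favourable modes are switched on.

\begin{claim}\label{c.circuit}
There is an absolute constant $c_2>0$ such that, with high probability, $F^\circ\ge c_2d$ on some circuit in $[-2L,2L]^2$ around $(-1,1)^2$.
\end{claim}

\begin{proof}
Let $\phi(t)=\frac43\cos2\pi t+\frac23\cos4\pi t$. Then $1+\phi=\frac13(1+2\cos2\pi t)^2$ is a probability density on $\T$, and $\int\phi^2=\frac{10}9$. Put $\phi_i(t)=\phi(5^it)$, so that $\phi_i\in E_i$. Let $Z_i$ and $Z_i'$ be the components of $Z$ and $Z'$ in $E_i$, and define
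\[ I=\big\{i:\ \|Z_i-\phi_i\|_\infty\le\tfrac1{100}\ \text{ and }\ \|Z'_i-\phi_i\|_\infty\le\tfrac1{100}\big\}. \]
The events $\{i\in I\}$ are independent, and their common probability is an absolute constant $p_1>0$. So with high probability $\mathcal G$ holds, $|I|\ge p_1d/2$, and $\|Z\|_2,\|Z'\|_2\le d$. We work on this event. Let $n$ be the index with $I_n=I$, and let $j=2n-1$.

The function $w=-\sum_{i\notin I}Z_i$ lies in $\calB_n$, and $\phi\ge-1$. Therefore
\[ m_j^-(Z)\ge\min\sum_{i\in I}Z_i\ge-1.01\,|I| . \]
To bound $m_j^+(Z)$ we use the Riesz product $\Pi=\prod_{i\in I}(1+\phi_i)\ge0$. An integer has at most one representation $\sum_ik_i5^i$ with integers $|k_i|\le2$. Hence $\int\Pi=1$, and the orthogonal projection of $\Pi$ onto $E$ is $\sum_{i\in I}\phi_i$. For every $w\in U_n$ it follows that
\[ \max(Z+w)\ge\int(Z+w)\Pi=\sum_{i\in I}\int Z_i(1+\phi_i)\ge\Big(\frac{10}9-\frac1{100}\Big)|I|\ge1.1\,|I| . \]
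Thus $m_j^+(Z)\ge1.1|I|$. The same two bounds hold for $Z'$.

Claim \ref{c.ind} holds simultaneously for all $j$, $\alpha$ and $\beta$, so we may apply it to our random $j$ and to $(Z,Z')$. It shows that $\Hor_{r_j}$ and $\Ver_{r_j}$ of $Y_j+Z\oplus Z'$ are both larger than $0.09|I|-1$. By (G1), there is a circuit in $[-2r_j,2r_j]^2$ around $(-r_j,r_j)^2$ on which $Y_j+Z\oplus Z'\ge0.09|I|-1$. By (c), each $\Delta_i$ with $i>j$ is at most $8\eps$ in absolute value on this square. So $|Y_{2N}-Y_j|\le16N\eps\le1$ there, and the claim holds with $c_2=p_1/25$.
\end{proof}

\subsection{Making the kernel non-negative}

\begin{proof}[Proof of Proposition \ref{p.periodic}]
We first identify the law of $F^\circ$. A standard Gaussian vector in $U_n$ is a stationary process with covariance
\[ \kappa_n(t)=2\sum_{i\notin I_n}\big(\cos(2\pi5^it)+\cos(4\pi5^it)\big), \]
and the same formula, with all $i$ included, gives the covariance of $Z$ and of $Z'$. So for odd $j$, with $n=\lceil j/2\rceil$ and $r=r_{j-1}$, the field $\Delta_j$ is stationary with covariance
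\[ a^2\big(\kappa_G(\tfrac xr)+\kappa_G(\tfrac yr)\big)+d^2\big(\kappa_G(\tfrac{x}{Pr})\kappa_n(y)+\kappa_G(\tfrac{y}{Pr})\kappa_n(x)\big). \]
For even $j$ the same holds with $\kappa_n(x)$ and $\kappa_n(y)$ exchanged. Thus $Z\oplus Z'$ and $Y_{2N}$ are independent, stationary and $L$-periodic, and their covariances are $D_4$-symmetric. Moreover:
\begin{itemize}
\item The field $Z\oplus Z'$ has variance $8d$. Its spectrum $\Xi\subset\Z^2$ has $8d$ points and is covered by four lacunary sets.
\item The field $Y_{2N}$ has variance at most $8Na^2/K=8N^{-13}$. Each of its frequencies has the form $\xi+K^{-m}e$, with $\xi\in\Xi\cup\{0\}$, $m\ge1$ and $e\in\{(\pm1,0),(0,\pm1)\}$. So its spectrum is disjoint from $\Z^2$ and is covered by $4(8d+1)$ lacunary sets.
\end{itemize}
Rescale both fields by the factor $L$, so that they live on $\T^2$. Let $Q'$ and $Q''$ be the trigonometric polynomials whose Fourier coefficients are the square roots of those of the two covariances. They are real and $D_4$-symmetric. As their spectra are disjoint, $(Q'+Q'')\star W_\T$ has the law of $F^\circ(L\,\cdot)$. By Lemma \ref{l.four},
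\[ \|(Q')^2\|_2\le Cd\quad\text{and}\quad\|(Q'')^2\|_2\le CdN^{-13}. \]

Let $\lambda=C_0\sqrt d$, where $C_0\ge1$ is an absolute constant to be chosen, and define
\begin{align*}
Q&=\lambda\Big(1+\frac{Q'}{2\lambda}\Big)^2+\Big(1+\frac{Q''}2\Big)^2\\
&=(Q'+Q'')+(\lambda+1)+\frac{(Q')^2}{4\lambda}+\frac{(Q'')^2}4 .
\end{align*}
Then $Q$ is non-negative and $D_4$-symmetric, and $0<\|Q\|_2\le CC_0\sqrt d$. Its degree is at most $5^{d+1}L$, which is at most $M$ by \eqref{e.deg}.

We bound the fields produced by the last three terms. The field $(\lambda+1)\star W_\T$ is a random constant with standard deviation $\lambda+1$, so with high probability it is at most $d^{3/4}$ in absolute value. The field $(Q')^2\star W_\T$ is a trigonometric polynomial of degree at most $4\cdot5^d$ in the variable $(Lx,Ly)$. So Lemma \ref{l.sup} and \eqref{e.deg} give, with high probability,
\[ \Big\|\frac{(Q')^2}{4\lambda}\star W_\T\Big\|_\infty\le\frac{Cd\sqrt d}{\lambda}=\frac{Cd}{C_0}\qquad\text{and}\qquad\|(Q'')^2\star W_\T\|_\infty\le CdN^{-13}N^{11}\le1 . \]
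Fix $C_0$ so that $C/C_0\le c_2/4$ in the first of these bounds. By Claim \ref{c.circuit}, with high probability $Q\star W_\T\ge c_2d/2$ on a circuit in $[-2,2]^2$ around $(-1/L,1/L)^2$. Since $L\le M$ and $d\ge c\log\log M$, the polynomial $Q_M=Q/\|Q\|_2$ has all the required properties.
\end{proof}

\section{Proof of the main results}\label{s.final}

From now on $x$ again denotes a point of $\R^2$. We begin with the upper bound.

\begin{proof}[Proof of Theorem \ref{t.upper}]
Property (P1) is part of Proposition \ref{p.rsw}. Let $\ell>\sqrt{2A(\kappa)}$. By Propositions \ref{p.rsw} and \ref{p.boost}, there is a $\gamma>1$ such that \eqref{e.boost} holds for all large $R$.

The same is true if \eqref{e.mrv} replaces Assumption \ref{a.weak}. In that setting, \cite[Theorem 1.7 and Remark 1.8]{MRV23} provide scales $R_n\to\infty$, with $R_{n+1}\le R_n(\log R_n)^{o(1)}$, such that for each $\eps>0$ the probability that $\{f\ge\eps\}$ crosses $[0,R_n]\times[0,5R_n]$ from left to right tends to zero. By planar duality and symmetry, $\Pro[T(5R_n,R_n)>-\eps]\to1$ for each $\eps>0$. Proposition \ref{p.boost} then gives \eqref{e.boost} along $(R_n)$, for some $\gamma>1$. Every large $R$ satisfies $R_n\le R\le R_n(\log R_n)^{o(1)}$ for some $n$. By (G2), a crossing at scale $R$ can be built from $(\log R)^{o(1)}$ crossings at scale $R_n$. So \eqref{e.boost} holds for all large $R$, with a slightly smaller $\gamma>1$.

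\medskip
Suppose that a rectangle is crossed lengthwise both by $\{f>-\ell\}$ and by $\{f<\ell\}$. A connected subset of $\{|f|\ge\ell\}$ lies in $\{f\le-\ell\}$ or in $\{f\ge\ell\}$, so no such subset of the rectangle joins its two long sides. By planar duality, $\{|f|<\ell\}$ crosses the rectangle lengthwise.

Apply \eqref{e.boost} to $f$ and to $-f$, and use the Borel--Cantelli lemma. Almost surely, for all large $n$, every domino of the grid $2^n\Z^2$ that lies in $[-2^{n+2},2^{n+2}]^2$ is crossed lengthwise by $\{|f|<\ell\}$. By (G2), these crossings form a connected set that contains a circuit around $B_{2^n}$. The sets for $n$ and $n+1$ intersect, as one sees from the dominoes $[0,2^n]\times[0,2^{n+1}]$ and $[0,2^{n+2}]\times[0,2^{n+1}]$. Their union over all large $n$ is thus an unbounded connected subset of $\{|f|<\ell\}$ that meets every unbounded connected set. This gives existence and uniqueness, both for $\calE_\ell$ and for $\{|f|\le\ell\}$.
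\end{proof}

For the lower bound we need a version of Proposition \ref{p.periodic} with a finite range of dependence. Call a kernel \textit{admissible} if it is non-negative, $C^\infty$, $D_4$-symmetric and compactly supported; the zero kernel is allowed. The next lemma is proved at the end of the section.

\begin{lemma}\label{l.block}
For every large integer $M$ there is an admissible kernel $q^M$ such that:
\begin{enumerate}
\item It is supported in $[-M^9,M^9]^2$, and satisfies $\|q^M\|_2=1$ and $\|q^M\|_\infty\le M^{-7}$.
\item For each multi-index $\alpha$, $\|\partial^\alpha q^M\|_2$ is bounded uniformly in $M$. For each $\delta>0$, the Fourier transform of $q^M$ is bounded outside $B_\delta$, uniformly in $M$.
\item Fix an admissible kernel $q_0$ and $\delta>0$. With probability tending to one as $M\to\infty$, there is a circuit in $B_{M^4}$ around $B_M$ on which
\[ q^M\star W\ge c_1\sqrt{\log\log M}-1\quad\text{and}\quad q_0\star W\ge-\delta . \]
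\end{enumerate}
\end{lemma}

We shall also use the following consequence of the Sobolev embedding: if $X$ is a smooth random field and $S$ is a finite union of cells of the grid $\Z^2$, then
\begin{equation}\label{e.sob}
\E\sup_S|X|^2\le C\sum_{|\alpha|\le2}\int_S\E|\partial^\alpha X(x)|^2\,dx .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.lower}]
Fix a sequence of radii tending to infinity along which $\omega(\rho)\log\log\rho\to A(\omega)$. We shall extract from it a subsequence $\rho_1<\rho_2<\cdots$, and set
\[ M_k=\lfloor\rho_k^{1/10}\rfloor,\qquad\sigma_k=\tfrac12\sqrt{\omega(\rho_k)},\qquad q_k=\sigma_kq^{M_k},\qquad f_k=q_k\star W . \]
The same white noise is used for all $k$; we shall not need the $f_k$ to be independent. Write $q_{<k}=\sum_{i<k}q_i$, and similarly for other partial sums. Note that $q_k$ is supported in $B_{\rho_k/2}$.

Having chosen $\rho_1,\dots,\rho_{k-1}$, we take $\rho_k$ so large that the following hold, with (i) omitted when $k=1$:
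\begin{itemize}
\item[(i)] $\sigma_k\le\sigma_{k-1}/4$ and $\E\sup_{B_{\rho_{k-1}}}|f_k|\le2^{-k}$;
\item[(ii)] $\|q_{<k}\|_1M_k^{-7}\le\sigma_k/2$;
\item[(iii)] With probability at least $1-2^{-k}$, there is a circuit in $B_{\rho_k}$ around $B_{M_k}$ on which $f_k\ge\sigma_k(c_1\sqrt{\log\log M_k}-1)$ and $f_{<k}\ge-1/k$.
\end{itemize}
Condition (i) can be met because $\omega\to0$, by \eqref{e.sob} and Lemma \ref{l.block}(2). Condition (ii) can be met because $A(\omega)>0$, so that $\sigma_k$ is at least a fixed multiple of $(\log\log\rho_k)^{-1/2}$. Condition (iii) is Lemma \ref{l.block}(3) with $q_0=q_{<k}$.

\medskip
Let $q=\sum_kq_k$ and $f=q\star W$. By (i) we have $\sum_{i\ge k}\sigma_i\le\frac43\sigma_k$. So by Lemma \ref{l.block}(2), the series for $q$ converges in every Sobolev space $H^m(\R^2)$, and the series for $\hat q$ converges uniformly away from the origin. In particular $\hat q$ is continuous on $\R^2\setminus\{0\}$ and does not vanish identically there. Hence Assumption \ref{a.strong} holds.

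Next we bound the covariance. Given $x$, let $k$ be the smallest index with $|x|\le\rho_k$. Then $(q_{<k}\star q_{<k})(x)=0$. Since $\|q_{\ge k}\|_\infty\le\frac43\sigma_kM_k^{-7}$, condition (ii) gives
\[ \kappa(x)\le2\|q_{<k}\|_1\|q_{\ge k}\|_\infty+\|q_{\ge k}\|_2^2\le\Big(\frac43+\frac{16}9\Big)\sigma_k^2\le\omega(\rho_k)\le\omega(|x|). \]

Finally, by (i) the series $\sum_{k\ge2}\sup_{B_{\rho_{k-1}}}|f_k|$ converges almost surely. So $f=\sum_kf_k$ locally uniformly, and $\sup_{B_{\rho_k}}|f_{>k}|\to0$. By (iii) and the Borel--Cantelli lemma, almost surely there is, for every large $k$, a circuit around $B_{M_k}$ on which
\[ f\ge\frac{c_1}2\sqrt{\omega(\rho_k)\log\log M_k}-o(1). \]
The right-hand side tends to $\frac{c_1}2\sqrt{A(\omega)}$. The same holds for $-f$. So, for every $\ell<\frac{c_1}2\sqrt{A(\omega)}$, there are circuits disjoint from $\calE_\ell$ around arbitrarily large discs, and all components of $\calE_\ell$ are bounded. This proves the theorem with $c_*=c_1/2$.
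\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Theorem \ref{t.upper} with $A(\kappa)=0$ shows that (i) implies (ii), and clearly (ii) implies (iii). If (i) fails then $A(\omega)>0$, and the field of Theorem \ref{t.lower} violates (P2). So (iii) fails.
\end{proof}

It remains to prove Lemma \ref{l.block}. We use the following special case of the sharpness theorem of Muirhead and Vanneuville.

\begin{theorem}[{\cite[Theorem 6.1]{MV20}}]\label{t.mv}
For every admissible kernel $q_0$ and every $\delta>0$ there are $b_1,b_2>0$ such that, for all $R\ge1$, the set $\{q_0\star W\ge-\delta\}$ crosses $[0,2R]\times[0,R]$ lengthwise with probability at least $1-b_1e^{-b_2R}$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{l.block}]
Fix an admissible $\chi$, supported in $[-1,1]^2$, with $\sum_{m\in\Z^2}\chi^2(\cdot+m)=1$. (Take an admissible $\chi_0$ with this support condition that is positive on $[-\frac12,\frac12]^2$, and divide it by $(\sum_m\chi_0^2(\cdot+m))^{1/2}$.) For every continuous function $\Psi$ on $\T^2$,
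\begin{equation}\label{e.unity}
M^{-18}\int_{\R^2}\Psi(z/M^3)\chi^2(z/M^9)\,dz=\int_{\R^2}\Psi(M^6z)\chi^2(z)\,dz=\int_{\T^2}\Psi .
\end{equation}
With $Q_M$ as in Proposition \ref{p.periodic}, define
\[ q^M(x)=M^{-9}\,Q_M(x/M^3)\,\chi(x/M^9). \]
The Fourier coefficients of $Q_M$ have absolute sum at most $2M+1$. Together with \eqref{e.unity}, this gives (1).

By Parseval's identity, each derivative of $Q_M(\cdot/M^3)$ has mean square at most one over a period. With the Leibniz rule this gives the first part of (2). The frequencies of $Q_M(\cdot/M^3)$ lie in $B_{2M^{-2}}$, and $\hat\chi$ decays rapidly. So once $2M^{-2}\le\delta/2$, the Fourier transform of $q^M$ is at most $CM^{10}(M^9\delta)^{-2}$ in absolute value outside $B_\delta$. This gives the second part of (2).

\medskip
For (3), we compare $q^M\star W$ with the periodic field
\[ F(x)=M^{-9}\int Q_M\big((x-z)/M^3\big)\,\chi(-z/M^9)\,dW(z). \]
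By \eqref{e.unity}, $F$ has the law of $(Q_M\star W_\T)(\cdot/M^3)$. The difference $X=q^M\star W-F$ is given by the same integral, with $\chi((x-z)/M^9)-\chi(-z/M^9)$ in place of $\chi(-z/M^9)$. For $x$ in $S=[-3M^3,3M^3]^2$, this factor and its $x$-derivatives of order at most two are bounded by $CM^{-6}$, and they vanish unless $z\in[-2M^9,2M^9]^2$. Hence $\E|\partial^\alpha X(x)|^2\le CM^{-12}$ for $x\in S$ and $|\alpha|\le2$, and \eqref{e.sob} gives $\E\sup_S|X|^2\le CM^{-6}$.

By Lemma \ref{l.sup} and Bernstein's inequality, with probability tending to one we have $\|\nabla F\|_\infty\le CM^{-2}\sqrt{\log M}$. We combine these two estimates with Proposition \ref{p.periodic}. With probability tending to one, there is a circuit $\gamma$ in $[-2M^3,2M^3]^2$ around $(-M^2,M^2)^2$ such that
\[ q^M\star W\ge c_1\sqrt{\log\log M}-1\quad\text{at all points within distance $10M$ of }\gamma . \]

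By Theorem \ref{t.mv} and the union bound, with probability tending to one each of the $O(M^4)$ dominoes of the grid $M\Z^2$ in $S$ is crossed lengthwise by $\{q_0\star W\ge-\delta\}$. By (G2), the crossings of the four dominoes that contain a given cell form a path-connected set, and the sets attached to two cells with a common side intersect. Cut $\gamma$ into arcs of diameter less than $M$, and join the cells that contain the endpoints of each arc through these sets. This produces a closed path $\gamma'$ in $\{q_0\star W\ge-\delta\}$ which, when suitably parametrised, is within distance $10M$ of $\gamma$ at all times. Since $\gamma$ avoids $(-M^2,M^2)^2$, the path $\gamma'$ avoids $B_M$ and has the same winding number as $\gamma$. It is the circuit required in (3).
\end{proof}

\end{document}
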